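\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\allowdisplaybreaks

\begin{document}

\begin{center}{\Large\bf Spectral gap for the Glauber dynamics of a continuous\\[1mm] particle system at phase coexistence}\end{center}
\begin{center}
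Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We study the Glauber (birth and death) dynamics of the Widom--Rowlinson gas in $\R^d$ at high activity, where two pure phases coexist. For every $d\ge3$ we prove that each pure phase satisfies a Poincar\'e inequality, so that the generator has a spectral gap. The gap is also bounded below uniformly over all finite unions of unit cubes with pure boundary condition. For $d=2$ we show that there is no gap. This confirms, for this model, the dependence on the dimension predicted by the droplet theory of Huse and Fisher. For $d=3$ it follows that a droplet of size $L$ disappears in time $O(L^2)$, which is the upper bound in Lifshitz' law. The proof combines a microscopic stress tensor with an inequality of Michael--Simon type.
\end{abstract}

\section{Introduction}

The subject of this paper is the speed of relaxation of a continuous particle system inside one of two coexisting phases. The equilibrium Glauber dynamics of a Gibbs measure $\mu$ is the birth and death process with Dirichlet form
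\begin{equation}\label{form}
\cE(F)=\int\sum_{x\in\gamma}\big(F(\gamma\setminus x)-F(\gamma)\big)^2\,\mu(d\gamma).
\end{equation}

For a positive pair potential $\phi$ and small activity $z$, Bertini, Cancrini and Cesi \cite{BCC} obtained a uniform spectral gap in finite volumes. Kondratiev and Lytvynov \cite{KL} constructed the dynamics in $\R^d$ and proved a Poincar\'e inequality for every pure Gibbs state when $z\int(1-e^{-\phi})\,dx<1$. Other proofs and extensions were given in \cite{Wu,BCDP,KKO}. These results belong to the regime without phase transition. Indeed, G\"obel {\it et al.}\ \cite{Go} have shown that, for positive, exponentially decaying potentials, the criterion of \cite{KKO} forces the Gibbs measure to be unique.

Whether a pure state has a gap when it is {\it not\/} the only Gibbs state is an old question, on the lattice as well. The obstruction consists of large droplets of the other phase, which are driven only by their curvature. A droplet of radius $R$ dissipates free energy at a rate proportional to the integral of its squared mean curvature, that is, to $R^{d-3}$. The theory of Huse and Fisher \cite{HF} thus leads one to expect a gap for $d\ge3$ and none for $d=2$, see also \cite{BM}.

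For the Ising model, the negative prediction was proved by Bodineau and Martinelli \cite{BM}. A gap in the plus phase is known on trees and on some other nonamenable graphs \cite{MSW,Bi}, where the boundary of a droplet is comparable with its volume. For Euclidean boxes with plus boundary condition, there are bounds on the relaxation time which grow with the size of the box, see \cite{GG} for $d=2$ and \cite{Su} for $d\ge3$, and there are results at zero temperature \cite{CMST}. We know of no short-range model in $\Z^d$ or $\R^d$ for which the positive prediction has been proved.

We prove it for the Widom--Rowlinson gas \cite{WR}. This system has two types of particles, each of activity $z$, and the only interaction is a hard core between unlike particles. For large $z$ it has two pure phases $\mu^+$ and $\mu^-$ \cite{Ru,CCK,GH}. Our main result (Theorem~\ref{main}) states that, for $d\ge3$ and $z\ge z_0(d)$, there is $\lambda>0$ such that
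\[
\cE(F)\ge\lambda\,\Var_{\mu^\pm}(F),\qquad F\in D(\cE).
\]

In Section~\ref{s2}, we derive the equilibrium estimates that we need. Section~\ref{s3} introduces the dynamics and two couplings.

In Section~\ref{s4}, we construct a bounded local stress tensor of Irving--Kirkwood type \cite{IK}. Its divergence has zero conditional expectation, and at an interface it is a tension. The second property is an approximate analogue of Modica's estimate \cite{Mo}, and we deduce it from McCann's displacement convexity \cite{Mc}.

Section~\ref{s5} is the core of the paper. Suppose that $f$ is concentrated on configurations with a large interface of bounded extent, and that $\cE(f)$ is small. Then, under $f^2\mu$, the forces on the interface nearly balance on all scales. This is impossible for a closed surface under tension, by an inequality of Michael--Simon type \cite{MS}. For the last step we project onto planes, an idea of Almgren which was recently developed in \cite{DP,FT,DGPR}.

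In Section~\ref{s6}, the resulting estimate is used twice, first for a polynomial bound on the relaxation time and then for the gap. In relation to the work quoted above, the following points are new:
\begin{enumerate}
\item The Poincar\'e inequality is obtained in the region of phase coexistence, in all dimensions $d\ge3$, including the borderline case $d=3$.
\item The gap is uniform over finite volumes of arbitrary shape with pure boundary condition.
\item For $d=3$, the bound $O(L^2)$ on the lifetime of a droplet holds at finite activity and without logarithmic corrections.
\end{enumerate}
We also adapt the idea of \cite{BM} to show that there is no gap for $d=2$.

Our argument requires large $z$ and gives no useful numerical value of $\lambda$. It relies on the conservation law which comes from continuous translations, and so it does not settle the corresponding question for the Ising model.

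\section{Gibbs measures and pure phases}\label{s2}

Let $d\ge2$. Positive constants $c,C$ may change from line to line and depend only on $d$. Constants $c_z,C_z$ may also depend on $z$. We write $\mu(F)=\int F\,d\mu$, and $\|F\|$ is the norm in $L^2$ of the measure under consideration. Balls $B(x,r)$ are open.

Let $\Gamma$ be the set of pairs $\gamma=(\gamma^+,\gamma^-)$ of locally finite subsets of $\R^d$ such that $|x-y|\ge1$ for $x\in\gamma^+$, $y\in\gamma^-$. We put $O^\pm:=\bigcup_{x\in\gamma^\pm}B(x,1)$, and $\gamma\cup x^\pm$ is $\gamma$ with a $\pm$ particle added at $x$.

A probability measure $\mu$ on $\Gamma$ is {\it Gibbs in\/} a bounded set $\La$ if, given the particles outside $\La$, those in $\La$ form two independent Poisson processes of intensity $z$ conditioned on $\gamma\in\Gamma$. In this case, given all other particles, the $\pm$ particles in a set $A\subset\La$ form a Poisson process on $A\setminus O^\mp$. This gives the Georgii--Nguyen--Zessin identity
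\begin{equation}\label{gnz}
\mu\Big(\sum_{x\in\gamma^\pm\cap\La}F(\gamma,x)\Big)=z\int_\La\mu\big(\one\{x\notin O^\mp\}F(\gamma\cup x^\pm,x)\big)\,dx .
\end{equation}

We identify $x\in\Z^d$ with the {\it cell\/} $x+[-\frac12,\frac12)^d$, and a set of cells with their union. The cell containing $y\in\R^d$ is $[y]$. For cells, distances and diameters are taken in the maximum norm, and cells at distance $1$ are adjacent. Let $\La_r(x)$ be the set of cells within distance $r$ of $x$, and $\La_r:=\La_r(0)$. For a set $U$ of cells, put
\[
U^\circ:=\{x:\La_1(x)\subset U\},\qquad\partial U:=U\setminus U^\circ,\qquad\overline U:=\bigcup_{x\in U}\La_1(x).
\]

For finite $U$, let $\mu_U^+$ be the law of independent Poisson processes of $+$ particles in $U$ and of $-$ particles in $U^\circ$, conditioned on $\gamma\in\Gamma$. It is convenient to add a fixed $+$ particle at the centre of every cell outside $U$. These particles do not interact with the others. The measure $\mu_U^+$ is Gibbs in $U^\circ$. We define $\mu_U^-$ symmetrically.

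As in Pirogov--Sinai theory, a cell $x$ is {\it $\pm$correct\/} if it contains a $\pm$ particle and $\La_1(x)$ contains no $\mp$ particle. The remaining cells are {\it incorrect}. Adjacent correct cells have the same sign. A {\it contour\/} is a connected component of the incorrect cells, and $S_k$ is the union of all contours of diameter $\ge k$. A {\it droplet\/} is a connected component of the cells which are not $+$correct. We will use two geometric facts.

\begin{description}
\item[(G1)] {\it If $V$ is finite and $V$, $V^c$ are connected, then $\partial V$ is connected. Every finite droplet contains a contour with the same bounding box.}
\item[(G2)] {\it If $x$ is incorrect, then $\La_2(x)$ contains a ball of radius $\frac12$ without particles, which lies in the cell $x$ or in $O^-$.}
\end{description}

The first part of (G1) holds because two closed connected sets covering $\R^d$ have a connected intersection. For the second part, let $V$ be the droplet with its holes filled. The cells of $\partial V$ belong to the droplet and touch $+$correct cells, so they are incorrect.

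In (G2), either the cell $x$ is empty or $\La_1(x)$ contains two unlike particles. In the latter case, centre the ball at a point of the segment between them whose distance from $\gamma^-$ is $\frac12$. We fix a grid of {\it small cubes\/} so fine that every ball of radius $\frac12$ contains one of them.

\begin{lem}\label{peierls}
For all sufficiently large $z$ and all finite $U,U'$, the following hold.
\begin{enumerate}
\item[\rm(i)] Under $\mu_U^+$, a given cell lies in a droplet of diameter $\ge n$ with probability at most $e^{-cz(n+1)}$, $n\ge0$.
\item[\rm(ii)] If $L\ge2$ and $k\ge\log L$, then $\mu_U^+(|S_k\cap\La_L|\ge m)\le e^{-m}$.
\item[\rm(iii)] If a set $A$ of cells has distance $\ge n$ from $U\triangle U'$, then the restrictions of $\mu_U^+$ and $\mu_{U'}^+$ to $A$ are within $C|A|e^{-cn}$ in total variation.
\end{enumerate}
\end{lem}

\begin{proof}
We use the random cluster representation \cite{CCK,GH}. Forget the types and link particles at distance $<1$. The resulting process has density proportional to $2^N$ with respect to the Poisson process in $U$, where $N$ is the number of clusters contained in $U^\circ$. Adding a point lowers $N$ by at most $C$. Hence a set $A\subset U$ is empty with probability at most $\exp(-2^{-C}z|A|)$. By (G2), a set $\Delta$ of incorrect cells yields $5^{-d}|\Delta|$ disjoint empty small cubes in $U$, which can be placed in at most $C^{|\Delta|}$ ways. Thus
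\begin{equation}\label{pe}
\mu_U^+(\text{all cells of $\Delta$ are incorrect})\le e^{-cz|\Delta|}.
\end{equation}

By (G1), the event in (i) yields a contour of $s\ge n+1$ cells within distance $s$ of the given cell. There are at most $C^s$ such sets, and (i) follows. In (ii), the contours of diameter $\ge k$ which meet $\La_L$ have $s\ge m$ cells in total. Their union can be chosen in at most $C^s|\La_L|^{s/k}$ ways, and $|\La_L|^{1/k}\le C$. So \eqref{pe} gives (ii).

For (iii), we use the exchange argument of \cite{vdB}. Superpose independent samples of the two measures and link unlike particles at distance $<1$. If all clusters meeting $A$ stay within distance $n-2$ of $A$, transfer each of their particles to the other sample. This is a measure preserving involution which exchanges the configurations in $A$. It remains to bound the probability that a cluster leads from a given cell to distance $n-1$.

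Such a cluster produces a chain of distinct droplets of the two samples, with consecutive members within distance $2$. By (G1), they contain contours of sizes $s_i$ such that $s:=\sum s_i\ge cn$ and consecutive contours are within distance $C(s_i+s_{i+1})$. There are at most $C^s$ such chains of contours. Each has probability at most $e^{-czs}$ by \eqref{pe}.
\end{proof}

From now on, $z$ is so large that Lemma~\ref{peierls} applies. By (iii), $\mu_U^\pm$ converges locally in total variation as $U\uparrow\Z^d$. The limits $\mu^\pm$ are the two pure phases of \cite{Ru,CCK}. They are Gibbs in every bounded set, they inherit the bounds of the lemma, and they are different by (i).

Next, we condition on the contours which enter a cube $\La$ of cells from outside. Let $\mu$ be Gibbs in $\La$. Let $W_\La$ be the connected component of $\La^c\cup\{\text{incorrect cells}\}$ which contains $\La^c$. Denote by $\Pi_\La$ the conditional expectation given $W_\La$ and the particles in $\overline{W_\La}$. For $\La=\La_k(x)$, we write $W_{x,k}$ and $\Pi_{x,k}$. Clearly,
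\begin{equation}\label{WS}
S_{2k}\subset W_{x,k},\qquad W_{x,k}\cap\La_j(x)\subset S_{k-j}\quad(j\le k).
\end{equation}
If $\La'\subset\La$, the data for $\La'$ determine those for $\La$, so that $\Pi_\La\Pi_{\La'}=\Pi_\La$. For every component $V$ of $W_\La^c$, the set $\partial V$ is connected by (G1) and consists of correct cells. We call their common sign the sign of $V$.

\begin{lem}\label{cond}
{\rm(i)} Under $\Pi_\La$, the configurations in the sets $V^\circ$ are independent and have laws $\mu^\pm_{V^\circ}$, according to the sign of $V$.

{\rm(ii)} For every cell $x$, we have $\Pi_\La\one\{x\in S_j\setminus W_\La\}\le Ce^{-cj}$. If $\La_j(x)\subset\La'\subset\La$, and $g$ depends only on the particles in $\La_{15}(x)$, $|g|\le1$, then
\[
\Pi_\La|\Pi_{\La'}g-\Pi_\La g|\le Ce^{-cj}.
\]
\end{lem}

\begin{proof}
Prescribing $W_\La$ and the signs imposes a condition on the particles in $\overline{W_\La}$ and only one further condition: $\partial(V^\circ)$ contains no particle of the sign opposite to that of $V$. Under these conditions, the particles in $V^\circ$ do not interact with any others. This proves (i), and the first bound in (ii) follows from Lemma~\ref{peierls}(i).

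By the same lemma, with conditional probability $\ge1-Ce^{-cj}$, no contour outside $W_\La$ of diameter $D\ge j/2$ comes within distance $D$ of $x$. On this event, $W_\La$ and $W_{\La'}$ coincide in $\La_{j/2}(x)$. The signs coincide there too. If $W_\La$ meets this cube, they are read off from the cells of the cube adjacent to $W_\La$. Otherwise, the cube lies in components $V'\subset V$. If, say, $V$ had sign $+$ and $V'$ had sign $-$, then (G1), applied to the droplet containing $\partial V'$, would give an excluded contour. Hence, on this event, $|\Pi_{\La'}g-\Pi_\La g|\le Ce^{-cj}$ by Lemma~\ref{peierls}(iii).
\end{proof}

We always use the version of $\Pi_\La$ given by (i), which is defined for every $\gamma\in\Gamma$.

\section{The Dirichlet form and the finite volume dynamics}\label{s3}

For $\mu=\mu^\pm$, consider the form \eqref{form}, with the sum over the particles of both types, on bounded measurable local functions. By \eqref{gnz},
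\begin{equation}\label{birth}
\cE(F)=\sum_\pm z\,\mu\Big(\int_{\R^d\setminus O^\mp}\big(F(\gamma\cup x^\pm)-F(\gamma)\big)^2dx\Big).
\end{equation}
As in \cite[Proposition~3.1]{KL}, this is the form of a symmetric operator, so it is closable. We denote its closure by $(\cE,D(\cE))$ and its generator by $H\ge0$.

For $\mu_U^+$, let $\cE_U$ be the form \eqref{form} with the sum over the particles in $U$. Let $H_U$ be its generator and $P_t:=e^{-tH_U}$. In this process, each particle in $U$ dies at rate $1$. Births of $+$ particles in $U$ and of $-$ particles in $U^\circ$ are proposed with intensity $z$, and are accepted if the hard core permits.

Let $K(R)$ be the least constant $K\ge1$ such that $\Var_{\mu_U^+}(f)\le K\cE_U(f)$ for all $U\subset\La_R$ and all bounded $f$. Our aim is to bound $K(R)$ uniformly in $R$.

\begin{lem}\label{rough}
A Poisson process of total intensity $m$, conditioned on an event which is preserved by the removal of points, satisfies $\Var f\le e^m\cE(f)$. In particular, $K(R)<\infty$.
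\end{lem}

\begin{proof}
Let $I_j$ be the integral of $(f(x_1,\dots,x_j)-f(x_1,\dots,x_{j-1}))^2$ over the allowed $j$-tuples with respect to the intensity measure, and let $Z$ be the partition function. Then $\cE(f)=Z^{-1}\sum_jI_j/(j-1)!$. Removing the points one at a time, we get
\[
\Var f\le\|f-f(\varnothing)\|^2\le Z^{-1}\sum_n\frac n{n!}\sum_{j\le n}m^{n-j}I_j\le e^m\cE(f).\qedhere
\]
\end{proof}

Let $\mathsf Q$ be the Markov kernel which resamples $\gamma^-$ given $\gamma^+$ under $\mu_U^+$. Since a Poisson measure has gap $1$, we have $\|f-\mathsf Qf\|^2\le\cE_U(f)$. By the spectral theorem,
\begin{equation}\label{spec}
\|f-P_tf\|^2\le t\,\cE_U(f),\qquad\cE_U(P_tf)\le t^{-1}\|f\|^2.
\end{equation}

\begin{lem}\label{dom}
Let $U\subset\La_R$ and $N\ge R+2$. Let $g$ be the density of $\mu^+_{\La_N}(\,\cdot\mid\gamma^+\cap\La_{R+1}=\varnothing)$ with respect to $\mu^+_{\La_N}$. Then $g\le e^{z|\La_{R+1}|}$. For any $\gamma$, the process in $U$ started from $\mathsf Q(\gamma,\cdot)$ can be coupled with the process in $\La_N$ started from $g\mu^+_{\La_N}$ so that, at all times, every droplet of the first lies in a droplet of the second.
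\end{lem}

\begin{proof}
The bound on $g$ follows from the conditional Poisson property. Call the two processes $\gamma_t$ and $\omega_t$. Since $\omega_0^-$ is Poisson in $\La_R$, we can arrange that $\gamma^-_t\subset\omega^-_t$ and $\gamma^+_t\supset\omega^+_t\cap U$ at $t=0$. Use common birth proposals, and common lifetimes for common particles. Then both inclusions persist, because $B(x,1)\subset U$ for $x\in U^\circ$. They imply that a cell which is $+$correct for $\omega_t$ is $+$correct for $\gamma_t$.
\end{proof}

For an integer $n\ge2$, put $b:=6\cdot3^dn$. Let $\cL_n(x)$ be the event that a droplet of diameter $\ge n$ meets $\La_{3b}(x)$. A {\it disagreement\/} is a cell in which two configurations differ.

\begin{lem}\label{sweep}
For every finite $U$, there is a Markov kernel $\mathsf B$ preserving $\mu_U^+$ such that $\|f-\mathsf Bf\|^2$ and $\|f-\mathsf B^*f\|^2$ are at most $CK(b)\cE_U(f)$. The transitions from any two configurations can be coupled with the following properties.
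\begin{enumerate}
\item[\rm(i)] Under $\mathsf B$ or $\mathsf B^*$, every final disagreement is within distance $3^{d+1}b$ of an initial one.
\item[\rm(ii)] Let $x\in b\Z^d$. If neither configuration is in $\cL_n(x)$, then after $\mathsf B$ they agree in $\La_{b/2}(x)$ with probability $\ge1-Ce^{-cn}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\La=\La_b(v)$, let $W^+$ be the component of $\La^c\cup\{\text{cells which are not $+$correct}\}$ containing $\La^c$, and let $U':=U\setminus\overline{W^+}$. As in Lemma~\ref{cond}(i), given $W^+$ and the particles in $\overline{W^+}$, the configuration in $U'$ has law $\mu^+_{U'}$. To {\it update\/} $\La$ means to resample from this law.

Divide $b\Z^d$ into its $3^d$ classes modulo $3b$. In one round, update all cubes with centres in one class. Let $\mathsf B$ consist of the $3^d$ rounds, so that $\mathsf B^*$ consists of the same rounds in reverse order. The updates of one round are commuting orthogonal projections which act in disjoint cubes. Hence a round moves $f$ by at most $(K(b)\cE_U(f))^{1/2}$ in norm, and the first assertion follows.

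For two configurations with domains $U'_1,U'_2$, couple the update maximally on the cells of $U_1'\cap U_2'$ at distance $\ge n$ from $U_1'\triangle U_2'$. If the configurations agree in $\overline\La$, no disagreement is created. This gives (i).

Call an update successful if the new configurations agree on those cells and have no droplet of diameter $\ge n$ in $U'_1$ and $U_2'$, respectively. By Lemma~\ref{peierls}, all updates of cubes meeting $\La_{3b}(x)$ are successful with probability $\ge1-Ce^{-cn}$. Droplets in $W^+$ are not changed by an update. So, in the situation of (ii), both configurations then stay outside $\cL_n(x)$.

Consider now the update of a cube $\La_b(v)$ which meets $\La_b(x)$. The droplets meeting it have diameter $<n$. Therefore $U_1'$ and $U_2'$ contain $U\cap\La_{b-n-1}(v)$, and they differ only within distance $n+1$ of a disagreement. So a successful update leaves no disagreement in $\La_{b-3n}(v)$, and creates new ones only within distance $3n$ of old ones. After the round containing $x$, the configurations agree in $\La_{b-3n}(x)$. At the end, they agree in $\La_{b-3^{d+1}n}(x)=\La_{b/2}(x)$.
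\end{proof}

\section{The stress tensor}\label{s4}

In this and the next section, $d\ge3$. For matrices, $M:M':=\sum_{i,j}M_{ij}M'_{ij}$. Let $\cK$ be the convex set of symmetric $d\times d$ matrices $M$ of operator norm $\le1$ such that
\[
\Tr M-\lambda_{\max}(M)\ge c_0 .
\]
A vector field with gradient in $\cK$ increases the area of every hypersurface. The constant $c_0\in(0,\frac12]$ is fixed by the next lemma, which is a dual form of a Michael--Simon inequality. Related estimates for matrix fields with controlled divergence are proved in \cite{DP,FT,DGPR}.

\begin{lem}\label{expand}
There is $c_0=c_0(d)$ with the following property. For any $N$ points of $\R^d$ and any $r>0$, there is a $1$-Lipschitz field $Y:\R^d\to\R^d$ such that $|Y|\le r\sqrt N$, and $\nabla Y\in\cK$ a.e.\ within distance $r$ of these points.
\end{lem}

\begin{proof}
We first work in the plane. Let $W$ be a union of $N$ discs of radius $r$, and let $D$ be the closed disc centred at $0$ with $|D|=|W|$. Let $\mathcal C$ be the set of $1$-Lipschitz maps $X:\R^2\to D$ which are gradients of convex functions. This set is convex, and compact for locally uniform convergence.

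For $X\in\mathcal C$, put $p(x):=x-X(x)$, and let $m_X$ be the image of $\one_W\,dx$ under $p$. By Brenier's theorem \cite{Br}, there is a unique continuous convex $u$ on $D$ with $u(0)=0$ whose gradient maps $\one_D\,dx$ to $m_X$. The supports of the measures $m_X$ are uniformly bounded, so these functions are uniformly Lipschitz. By compactness and uniqueness, $u$ depends continuously on $X$. Let $\Phi X(x)$ be the point $a\in D$ which minimizes $u(a)+\frac12|x-a|^2$. Then $\Phi X$ is the gradient of the Legendre transform of $u+\frac12|\cdot|^2$, and $\Phi$ maps $\mathcal C$ continuously into itself. By the Schauder--Tychonoff theorem, it has a fixed point $X$.

We claim that $\nabla X$ has the eigenvalue $1$ a.e.\ in $W$. Otherwise, there is a compact $W_0\subset W$ of positive area on which $X$ is differentiable with both eigenvalues in $[0,1)$. Suppose that $\nabla u(a)=p(x)$ with $x\in W_0$. The point $x':=a+\nabla u(a)$ satisfies $X(x')=a$ and $p(x')=p(x)$. The level sets of $p$ are convex, since $p$ is the gradient of a convex function, and $\nabla p(x)$ is invertible. Hence $x'=x$, and $a\in X(W_0)$. This leads to the contradiction
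\[
|W_0|\le m_X(p(W_0))\le|X(W_0)|\le\int_{W_0}\det\nabla X<|W_0| .
\]

Since $d\ge3$, there are orthogonal projections $\pi_1,\dots,\pi_J$ onto planes such that every unit vector $n$ has $|\pi_in|^2\le\frac12$ for some $i$. Construct $X_i$ in the $i$-th plane for the projected points, and let $Y:=J^{-1}\sum_iX_i\circ\pi_i$. Near the given points, the matrices $M_i:=\nabla(X_i\circ\pi_i)$ satisfy $0\le M_i\le\pi_i$ and $\Tr M_i\ge1$. So $\Tr M_i-n\cdot M_in\ge1-|\pi_in|^2$, and we may take $c_0=1/(2J)$.
\end{proof}

Let $E_x$ denote the conditional expectation given the particles outside $\La_{14}(x)$.

\begin{prop}\label{stress}
There are $c_1\in(0,c_0]$ and $C$, depending only on $d$, with the following property. For every $\eps\in(0,1)$ and all sufficiently large $z$, there is a measurable field of symmetric matrices $\tau(y)=\tau(y,\gamma)$, $y\in\R^d$, depending only on the particles in $\La_{13}([y])$, such that:
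\begin{description}
\item[(T1)] $|\tau(y)|\le C$ and $\mu^\pm(\tau(y))=0$;
\item[(T2)] $\tau(y):M\ge c_1\one\{[y]\text{ is incorrect}\}-\eps$ for all $M\in\cK$;
\item[(T3)] $E_x\int\tau:\nabla X\,dy=0$ whenever the measure is Gibbs in $\La_{14}(x)$ and $X$ is a Lipschitz field supported in $\La_1(x)$.
\end{description}
\end{prop}

For the proof, we introduce two {\it contact measures\/} on pairs $(x,n)\in\R^d\times\mathbb S^{d-1}$. With $dn$ denoting the surface measure, they are
\begin{align*}
\int h\,d\kappa^+&:=\sum_{x\in\gamma^+}\int\one\{x+n\notin O^+\}\,h(x,n)\,dn,\\
\int h\,d\kappa^-&:=\sum_{y\in\gamma^-}\int\one\{y-n\notin O^-\}\,h(y-n,n)\,dn .
\end{align*}
Put $\kappa:=\frac12(\kappa^++\kappa^-)$ and
\[
\mathbb K(d\gamma,dx,dn):=z\,\one\{x\notin O^-,\ x+n\notin O^+\}\,\mu(d\gamma)\,dx\,dn .
\]
Suppose that, on the support of $h$, both $x$ and $x+n$ lie in a set in which $\mu$ is Gibbs. Then \eqref{gnz} gives
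\begin{equation}\label{contact}
\mu\Big(\Psi\int h\,d\kappa^+\Big)=\int h\,\Psi(\gamma\cup x^+)\,d\mathbb K,\qquad
\mu\Big(\Psi\int h\,d\kappa^-\Big)=\int h\,\Psi(\gamma\cup(x+n)^-)\,d\mathbb K .
\end{equation}
In particular, $\kappa^+$ and $\kappa^-$ have the same mean.

If $x\in\gamma^+$, $x+n\notin O^+$ and $0<s<1$, then $x$ is the unique $+$ particle nearest to $x+sn$. Using polar coordinates, and arguing in the same way for $\kappa^-$, we get, for $h\ge0$,
\begin{equation}\label{cones}
\int\!\!\int_0^1h(x+sn)s^{d-1}ds\,d\kappa^+\le\int h,\qquad
\int\!\!\int_0^1h(x+sn)(1-s)^{d-1}ds\,d\kappa^-\le\int h .
\end{equation}
Thus $\kappa^\pm$ have mass at most $C$ per cell. Define the matrix-valued measure
\[
T:=(\one_{O^+}+\one_{O^-}-1)\,I\,dy-\int\!\!\int_0^1n\otimes n\;\delta_{x+sn}\,ds\,d\kappa .
\]
For a smooth field $X$ with compact support, the divergence theorem in $O^+$ and $O^-$ yields
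\begin{equation}\label{ward}
\int\nabla X:dT=\frac12\int\big(X(x)+X(x+n)\big)\cdot n\;d(\kappa^+-\kappa^-),
\end{equation}
and the right hand side has mean zero by \eqref{contact}.

Fix a smooth even function $\phi$ with $\one_{[-3,3]^d}\le\phi\le\one_{[-4,4]^d}$. The next lemma will show that, for large $z$, the mean of $T$ is nearly nonnegative.

\begin{lem}\label{modica}
Let $\mu_j$ be Gibbs in $[-11,11]^d$ with activity $z_j\to\infty$. Then
\[
\limsup_{j\to\infty}\ \mu_j\Big(\int\!\!\int_0^1\phi(x+sn)\,ds\,d\kappa-\int_{O^+\cap O^-}\phi\Big)\le0 .
\]
\end{lem}

\begin{proof}
We multiply $\kappa^\pm$ and $\mathbb K=\mathbb K_j$ by a continuous function of $x$ which lies between $\one_{[-5,5]^d}$ and $\one_{[-6,6]^d}$. This does not affect the assertion, and all masses become bounded by $C$.

{\it Step 1.} We claim that, for $\delta,a>0$, there is $v>0$ with the following property. Let $P\subset\{\delta\le|p|\le3\}$ be closed, and let $\Sigma:=\{n\in\mathbb S^{d-1}:\dist(n,P)\ge1\}$ have area $\ge a$. Then $\{y\in B(0,1):\dist(y,P)>1\}$ has volume $\ge v$.

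In the Hausdorff topology, the area is upper semicontinuous in $P$ and the volume is lower semicontinuous. By compactness, it is enough to show that the latter set is not empty. Let $n$ be a density point of $\Sigma$. A point $p\in P$ with $|p-n|=1$ must equal $2n$, since otherwise $B(p,1)$ would cut from the sphere a cap having $n$ on its boundary. It follows that $\dist((1-t)n,P)>1$ for small $t>0$.

{\it Step 2.} For each $\delta>0$, we have $\mathbb K_j\{\dist(x,\gamma^+)\ge\delta\}\to0$. To see this, split the set according to whether the area of $\{n:x+n\notin O^+\}$ is less than $a$. By \eqref{gnz}, the first part has mass at most $a$ times the mean number of $\delta$-isolated $+$ particles in $[-6,6]^d$, hence at most $Ca\delta^{-d}$. On the second part, $|B(x,1)\setminus O^+|\ge v$ by Step~1. Given $\gamma^+$, the event $x\notin O^-$ then has probability at most $e^{-z_jv}$. So this part has mass at most $Cz_je^{-z_jv}$. Let $j\to\infty$ and then $a\to0$. In the same way, $\mathbb K_j\{\dist(x+n,\gamma^-)\ge\delta\}\to0$.

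{\it Step 3.} Regard $\gamma^\pm\cap[-9,9]^d$ as points of the compact space of closed subsets of this cube. Pass to a subsequence which realizes the $\limsup$, and along which these sets and the measures $\kappa^\pm$ converge jointly in law to $(E^+,E^-,\hat\kappa^+,\hat\kappa^-)$. Then $\dist(E^+,E^-)\ge1$, the measure $\hat\kappa^+$ lives on $\{x\in E^+\}$, the measure $\hat\kappa^-$ lives on $\{x+n\in E^-\}$, and \eqref{cones} persists.

Apply \eqref{contact} with continuous $h$ and with $\Psi$ a continuous function of the two sets. By Step~2, the two right hand sides have the same limit. So $\hat\kappa^+$ and $\hat\kappa^-$ have the same conditional mean $\hat\kappa$ given $(E^+,E^-)$. The measure $\hat\kappa$ lives on unit segments from $E^+$ to $E^-$, and it satisfies {\it both\/} inequalities \eqref{cones}.

{\it Step 4.} Fix $E^\pm$ and an integer $m\ge2$. For $0\le i<m$, let $\rho_i$ be the image of $\hat\kappa\otimes ds$, $s\in(0,1/m)$, under the map $(x,n,s)\mapsto x+(s+i/m)n$. By \eqref{cones}, $\rho_0$ and $\rho_{m-1}$ have densities at most $q:=(1-1/m)^{1-d}$.

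Our parametrization couples these two measures, and it moves every point by exactly $1-1/m$. No coupling has a smaller mean displacement, because the $1$-Lipschitz function $\dist(\cdot,E^+)$ equals $s$ at $x+sn$ for $0\le s\le1$. By Jensen's inequality, the coupling is optimal for the quadratic cost. So the $\rho_i$ are displacement interpolants. By McCann's theorem \cite{Mc}, the integral of the $p$-th power of the density is convex along such an interpolation for each $p>1$. Letting $p\to\infty$, we see that every $\rho_i$ has density at most $q$.

The $\rho_i$ live on disjoint sets, as the values of $\dist(\cdot,E^+)$ show. These sets lie in $G:=\{y:\dist(y,E^+)<1,\ \dist(y,E^-)<1\}$. Summing over $i$ and letting $m\to\infty$, we get
\[
\int\!\!\int_0^1\phi(x+sn)\,ds\,d\hat\kappa\le\int_G\phi .
\]
The right hand side is lower semicontinuous in $(E^+,E^-)$. Taking expectations completes the proof.
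\end{proof}

\begin{proof}[Proof of Proposition~\ref{stress}]
Let $\la\cdot\ra$ be the Gibbs expectation in $\La_{12}([y])$ given the particles outside. Put
\[
T_y:=\int\phi(w-y)\,T(dw),\qquad g:=\Big\la\int_{O^+\cap O^-}\phi(w-y)\,dw\Big\ra,\qquad\iota:=\one\{[y]\text{ is incorrect}\}.
\]
Below, $o(1)$ refers to $z\to\infty$ and is uniform in $y$ and in the boundary condition.

By \eqref{gnz}, $z\la\int_{(O^+\cup O^-)^c}\phi(w-y)\,dw\ra$ is bounded by the mean number of $1$-isolated $+$ particles in $y+[-4,4]^d$, hence by $C$. Together with Lemma~\ref{modica}, this gives
\[
\la T_y\ra=gI-N+o(1),\qquad\text{where }N\ge0,\quad\Tr N\le g+o(1).
\]
Matrices $M\in\cK$ have $\lambda_{\max}(M)>0$ and $c_0\le\Tr M\le d$. Therefore $\la T_y\ra:M\ge c_0g-o(1)$. Also, $|\la T_y\ra|\le Cg+o(1)$.

If $\iota=1$, then $\La_2([y])$ contains an empty small cube, by (G2). The probability that a given small cube is empty while a quarter of it lies outside $O^+$, or outside $O^-$, is at most $2e^{-cz}$. In the remaining case, half of the cube lies in $O^+\cap O^-$. Hence $\la\iota\ra\le Cg+o(1)$. Now set
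\[
\tau(y):=\la T_y\ra+c_2\big(\iota-\la\iota\ra\big)I-\mu^+(T_y).
\]
By Lemma~\ref{peierls}(i), $\mu^+(g)=o(1)$, and so $\mu^+(T_y)=o(1)$. For a sufficiently small $c_2=c_2(d)$, we obtain (T2) with $c_1=c_0c_2$. Property (T1) holds because $T$ is invariant under the exchange of types. Finally, (T3) follows from \eqref{ward} for the field $\phi*X$, applied under $E_x$ and under $\mu^+$.
\end{proof}

\section{Coercivity on large contours}\label{s5}

Fix $A\ge d+2$. In this section, constants may also depend on $A$. Only two values of $A$ will be used, both determined by $d$. Put
\[
\alpha:=\frac1{20(A+d)},\qquad\ell(L):=\lceil L^\alpha\rceil,\qquad\eta:=\frac{3^{-d}}{40},\qquad u_L:=\frac{|S_{\ell(L)}\cap\La_L|}{\eta L}.
\]
Since no good bound on $K$ is available yet, we first work with the auxiliary form
\[
\cD_L(f):=\sum_{x\in\La_{2L}}\Big(\|f-E_xf\|^2+\sum_{k=1}^{10\ell(L)}k^{-A}\|f-\Pi_{x,k}f\|^2\Big).
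\]

\begin{prop}\label{coerc}
Let $z$ and $L$ be sufficiently large, and let $\mu$ be Gibbs in $\La_{3L}$. If a bounded function $f$ vanishes outside $\{u_L\ge\frac12,\ u_{2L}\le1\}$, then $\|f\|^2\le C\cD_L(f)$.
\end{prop}

The proof requires four lemmas. We take $\tau$ from Proposition~\ref{stress}. The parameters are chosen in this order: first $\eps$ small, which determines how large $z$ must be, then a large scale $r_0$, and then $L$ large.

We may assume that $\|f\|=1$ and $\cD:=\cD_L(f)\le1$. Write
\[
\nu:=f^2\mu,\qquad\ell:=\ell(2L),\qquad S:=S_\ell\cap\La_{2L},\qquad D(y):=\dist([y],S).
\]
Let $\Pi$ be a conditional expectation, let $\theta$ be an indicator with $\Pi\theta=\theta$, and let $0\le g\le C$ with $\Pi g\le\delta$. From $f^2\le2(\Pi f)^2+2(f-\Pi f)^2$, we get
\begin{equation}\label{loceq}
\nu(\theta g)\le2\delta\,\nu(\theta)+C\|f-\Pi f\|^2 .
\end{equation}

Let $\mathcal M:=(S_{\ell/2}\setminus S_{8\ell})\cap\La_{2L}$. A cell $x\in\mathcal M$ is not in $W_{x,8\ell}$. So Lemma~\ref{cond}(ii) and \eqref{loceq} give $\nu(|\mathcal M|)\le C\ell^A$. Consequently,
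\begin{equation}\label{mass}
|S|\le L\quad\nu\text{-a.s.},\qquad\nu(|S\cap\La_L|)\ge\eta L/3 .
\end{equation}
Call a cell of $\La_{7L/4}$ {\it regular\/} if its distance from $\mathcal M$ exceeds $2\ell$, and {\it irregular\/} otherwise. The $\nu$-mean number of irregular cells is at most $C\ell^{A+d}\le CL^{1/20}$. By \eqref{WS}, for regular $x$,
\begin{equation}\label{reg}
W_{x,3\ell}\cap\La_{2\ell}(x)=W_{x,4\ell}\cap\La_{2\ell}(x)=S\cap\La_{2\ell}(x).
\end{equation}

We now average the stress over the bulk phases. Put $\sigma(y):=\Pi_{[y],3\ell}\tau(y)$ if $[y]$ is regular and $D(y)\le\ell$. Otherwise, put $\sigma(y):=\one_S(y)I$. Then
\begin{equation}\label{sigma}
|\sigma(y)|\le Ce^{-cD(y)},\qquad\sigma(y):M\ge c_1\one_S(y)-C\sqrt\eps\,e^{-cD(y)}\quad(M\in\cK).
\end{equation}
The first bound follows from \eqref{reg}, (T1), and Lemmas~\ref{cond}(i) and \ref{peierls}(iii). The same argument gives $|\Pi_{[y],3\ell}\tau(y)|\le Ce^{-c\ell}$ if $[y]$ is regular and $D(y)>\ell$. The second bound follows from the first and (T2), because $\min(\eps,t)\le\sqrt{\eps t}$.

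In the four lemmas, we fix a scale $r\in[r_0,L^{3/5}]$, and we put
\[
k:=\lceil\log^2r\rceil,\qquad S':=S_{k/2}\supset S .
\]
A cell $v\in\La_{3L/2}$ is called {\it active\/} if $r>\ell/10$, or if $W_{v,3\ell}$ meets $\La_{10r}(v)$. This property does not depend on the particles in $\La_{9r}(v)$, since a path of incorrect cells may be stopped when it first enters $\La_{10r}(v)$. By \eqref{reg}, every regular cell of $\La_{3L/2}$ within distance $10r$ of $S$ is active. Let $\mathcal U$ be the set of cells within distance $10r$ of an active cell.

The first lemma compares $\sigma$ with averages taken on the much smaller scale $k$. Put
\[
\xi_x:=\one\{x\in S'\setminus S\}+\int_{\La_1(x)}\big(|\Pi_{x,k}\tau(y)-\sigma(y)|+|\Pi_{[y],k}\tau(y)-\sigma(y)|\big)\,dy .
\]

\begin{lem}\label{replace}
We have $\nu(\sum_{x\in\mathcal U}\xi_x)\le Cr^{-3/2}L$. In particular, $\nu(|S'\cap\mathcal U|)\le CL$.
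\end{lem}

\begin{proof}
The cells $x$ for which $\La_1(x)$ contains an irregular cell contribute at most $CL^{1/20}$. For the other cells, $\xi_x\le\xi'_x+Ce^{-c\ell}$, where $\xi'_x$ is defined with $\Pi_{[y],3\ell}\tau(y)$ in place of $\sigma(y)$ and $W_{x,4\ell}$ in place of $S$. By Lemma~\ref{cond}(ii), $\Pi_{x,4\ell}\xi_x'\le Ce^{-ck}$.

If $r\le\ell/10$, let $\theta_x$ be the indicator that $W_{x,4\ell}$ meets $\La_{20r}(x)$. By \eqref{WS} and \eqref{reg}, it equals $1$ for regular $x\in\mathcal U$, and it vanishes unless $\dist(x,S)\le20r$. If $r>\ell/10$, let $\theta_x:=1$. In both cases, $\sum_{x\in\La_{7L/4}}\theta_x\le Cr^CL$ $\nu$-a.s. By \eqref{loceq}, the total is at most $Ce^{-ck}r^CL+C\ell^A+CL^{1/20}\le Cr^{-3/2}L$.
\end{proof}

For a vector field $X$, let $\|X\|_x$ be the essential supremum of $|X|+|\nabla X|$ on $\La_1(x)$.

\begin{lem}[Balance of forces]\label{virial}
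Let $X=X(\gamma)$ be a random Lipschitz field. Assume that, for all $\gamma$ and $x$,
\begin{enumerate}
\item[\rm(a)] $\|X\|_x\le Cr$, and $\|X\|_x=0$ unless $x$ is within distance $3r$ of an active cell;
\item[\rm(b)] $\|X(\gamma)-X(\gamma')\|_x\le\delta$ if $\gamma'=\gamma$ outside $\La_k(x)$.
\end{enumerate}
Then
\[
\nu\Big(\int\sigma:\nabla X\Big)\le C\big(r\sqrt{L\cD}+\delta L+r^{-1/2}L\big).
\]
\end{lem}

\begin{proof}
Let $(\chi_x)$ be a partition of unity by translates of a Lipschitz function, with $\chi_x$ supported in $\La_1(x)$. Let $X^x$ be the field $X$ evaluated after deleting the particles in $\La_k(x)$, and put $F_x:=\int\tau:\nabla(\chi_xX^x)$. Then $|F_x|\le Cr$, and $E_xF_x=0$ by (T3).

Let $\theta_x$ be the indicator that $x$ is within distance $3r$ of an active cell and that $W_{x,k}$ meets $\La_{16}(x)$. Then $E_x\theta_x=\Pi_{x,k}\theta_x=\theta_x$, and $\sum_x\theta_x\le C|S'\cap\mathcal U|$ by \eqref{WS}.

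If $W_{x,k}$ misses $\La_{16}(x)$, the conditional law under $\Pi_{x,k}$ is Gibbs in $\La_{14}(x)$. In that case, $\int(\Pi_{x,k}\tau):\nabla(\chi_xY)=0$ for all Lipschitz fields $Y$, by (T3). Hence
\[
\Big|\int\sigma:\nabla X-\sum_x\theta_x\Pi_{x,k}F_x\Big|\le Cr\sum_{x\in\mathcal U}\xi_x+C\delta\sum_x\theta_x .
\]
By Lemma~\ref{replace}, the $\nu$-mean of the right hand side is at most $C(r^{-1/2}+\delta)L$.

Fix $x$ and omit it from the notation, keeping it only in $E_x$. We write $\Pi_kF=F-(F-\Pi_kF)$. First,
\[
|\nu(\theta F)|=\big|\mu\big(\theta F\,(f^2-(E_xf)^2)\big)\big|\le Cr\|\theta f\|\,\|f-E_xf\| .
\]
Next, $F-\Pi_kF=\sum_{j=1}^k\Delta_j$, where $\Delta_1:=F-\Pi_1F$ and $\Delta_j:=\Pi_{j-1}F-\Pi_jF$ for $j\ge2$. We have $\Pi_j\Delta_j=0$, and $\Pi_j\Delta_j^2\le Cr^2e^{-cj}$ by Lemma~\ref{cond}(ii). Expanding $f^2$ around $\bar f:=\Pi_kf$, we obtain
\begin{align*}
\big|\nu\big(\theta(F-\Pi_kF)\big)\big|&\le2\sum_{j\le k}\big|\mu\big(\theta\bar f\,(f-\Pi_jf)\Delta_j\big)\big|+Cr\|f-\bar f\|^2\\
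&\le Cr\|\theta f\|\sum_{j\le k}e^{-cj}\|f-\Pi_jf\|+Cr\|f-\Pi_kf\|^2 .
\end{align*}
Finally, sum over $x$. Since $\sum_x\|\theta_xf\|^2\le CL$, the Cauchy--Schwarz inequality gives the bound $Cr\sqrt{L\cD}+Crk^A$. The last term is at most $Cr^{-1/2}L$.
\end{proof}

We first use this lemma to show that $S$ is more than one-dimensional at most of its cells. The test field is the one from the monotonicity formula for minimal surfaces. Put $\beta:=1/(6d)$ and $m(v):=|S'\cap\La_{5r}(v)|$. Let $\Theta$ be the set of $v\in S\cap\La_{3L/2}$ with $m(v)\le r^{1+\beta}$.

\begin{lem}\label{thin}
We have $\nu(|\Theta|)\le C(r\sqrt{L\cD}+r^{-\alpha/2}L)$.
\end{lem}

\begin{proof}
Let $\rho:=r^\alpha$, so that $\rho^{3/2}\le r^\beta$ and $\rho\le\ell/2$. Put $\psi(s):=(1+s/\rho)^{-3/2}$ and
\begin{align*}
X_v(y)&:=\big(\psi(|y-v|)-\psi(r)\big)_+\,(y-v),\\
a_v&:=\one\{v\in S',\ v\text{ is active}\}\,\min\big\{1,\,(2-m(v)r^{-1-\beta})_+\big\}.
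\end{align*}
We apply Lemma~\ref{virial} to $X:=\sum_va_vX_v$.

Only cells $v\in\La_{2r}(x)$ contribute to $\|X\|_x$, and at most $2r^{1+\beta}$ of them have $a_v\ne0$. Moreover, $\|X_v\|_x\le Cr^\beta(1+|x-v|)^{-1/2}$. The sum of $(1+|x-v|)^{-1/2}$ over any $n$ cells $v$ is at most $Cn^{1-1/(2d)}$. Hence
\[
\sum_{v:\,a_v\ne0}\|X_v\|_x\le Cr^{1-\beta},
\]
and (a) holds. A change of the particles in $\La_k(x)$ changes $S'$ only in $\La_{2k}(x)$. For $v$ in this cube, $\|X_v\|_x\le Ck$. For the other $v\in\La_{2r}(x)$, the weight $a_v$ changes by at most $Ck^dr^{-1-\beta}$. So (b) holds with $\delta=Ck^{d+1}$.

In $B(v,r)$, we have $\nabla X_v=\psi(|y-v|)(I-t\,e\otimes e)-\psi(r)I$, where $e$ is a unit vector and $0\le t\le\frac32$. Since $d\ge3$, the matrix $I-t\,e\otimes e$ belongs to $\cK$. In this ball, we also have
\[
e^{-cD(y)}\le e^{-cr}+\sum_{x\in S\cap\La_{5r}(v)}e^{-c\dist(x,[y])},\qquad\psi(|y-v|)\le(1+|x-y|)^{3/2}\psi(|x-v|).
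\]
Therefore \eqref{sigma} gives
\[
\int\sigma:\nabla X_v\ge(c-C\sqrt\eps)\sum_{x\in S,\ |x-v|\le r/2}\psi(|x-v|)-C\psi(r)m(v)-C .
\]
We take $\eps$ so small that the first coefficient is at least $c/2$. If $a_v\ne0$, then $\psi(r)m(v)\le2$. If $v\in S$, the contour through $v$ has at least $\rho$ cells in $\La_\rho(v)$, so that the sum is at least $c\rho$. Thus
\[
\int\sigma:\nabla X\ge c\rho\sum_{v\in S}a_v-C|S'\cap\mathcal U| .
\]
Every regular $v\in\Theta$ has $a_v=1$. The assertion now follows from Lemmas~\ref{replace} and \ref{virial}, since $k^{d+1}/\rho\le Cr^{-\alpha/2}$.
\end{proof}

Fix a smooth probability density $\varphi$ supported in $B(0,1)$, and let $\varphi_r:=r^{-d}\varphi(\cdot/r)$. We measure the force on scale $r$ by
\[
G(y):=\int\sigma(w)\,(\nabla\varphi)\Big(\frac{w-y}r\Big)\,dw,\qquad J_r:=r^{-d}\int_{\La_{4L/3}}|G(y)|\,dy .
\]
For every bounded vector field $a$ with compact support,
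\begin{equation}\label{dual}
\int\sigma:\nabla(r\varphi_r*a)=r^{-d}\int a\cdot G .
\end{equation}

\begin{lem}\label{force}
We have $\nu(J_r)\le C(r\sqrt{L\cD}+r^{-\alpha/2}L)$.
\end{lem}

\begin{proof}
Let $\Omega$ be the union of the active cells of $\La_{4L/3}$, and let $t:=r^{1+\beta/2}$. Define $G'$ like $G$, with $\Pi_{[w],k}\tau(w)$ in place of $\sigma(w)$, and put $a:=\one_\Omega\,G'/\max(t,|G'|)$. Distinguishing the cases $|G'|\ge t$ and $|G'|<t$, we find that
\begin{equation}\label{split}
|G|\le a\cdot G+2|G-G'|+2\min(|G|,t)\qquad\text{on }\Omega .
\end{equation}

A change of the particles in $\La_k(x)$ changes $G'$ by at most $Ck^d$. So Lemma~\ref{virial} applies to $X=r\varphi_r*a$, with $\delta=Ck^dr/t\le Cr^{-\alpha/2}$. By \eqref{dual}, this bounds the contribution of the first term in \eqref{split}. For the second term, $r^{-d}\int_\Omega|G-G'|\le C\sum_{x\in\mathcal U}\xi_x$, and we use Lemma~\ref{replace}.

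For the third term, write $G=G_1+G_2+G_3$. Here $G_1$ comes from the points $w$ with $D(w)\ge r$, and $G_2$ comes from the other points which have a nearest cell of $S$ in $\Theta$. By \eqref{sigma},
\[
r^{-d}\int|G_1|\le Ce^{-cr}|S|,\qquad r^{-d}\int|G_2|\le C|\Theta| .
\]
If $y\in\Omega$ and $G_3(y)\ne0$, then $[y]$ is within distance $3r$ of a cell $v$ with $m(v)>r^{1+\beta}$. Among such cells, take a maximal family with disjoint cubes $\La_{5r}(v)$. These cubes lie in $\mathcal U$, so the family has at most $r^{-1-\beta}|S'\cap\mathcal U|$ members. Hence
\[
r^{-d}\int_\Omega\min(|G_3|,t)\le Cr^{-\beta/2}|S'\cap\mathcal U| .
\]
Lemmas~\ref{replace} and \ref{thin} now bound the third term.

Finally, $G=G_1$ on the regular cells of $\La_{4L/3}\setminus\Omega$, and each irregular cell contributes at most $C$ to $J_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{coerc}]
Fix a configuration with $|S|\le L$. Let $Y$ be the field of Lemma~\ref{expand} for the centres of the cells of $S$ and the radius $3\sqrt d\,r_0$. Choose $\zeta$ with $\one_{\La_L}\le\zeta\le\one_{\La_{5L/4}}$ and $|\nabla\zeta|\le C/L$. Put $r_j:=2^jr_0$, and let $j_*$ be the first index with $2^{j_*}\ge\sqrt L$. Define
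\[
X_{-1}:=\zeta Y,\qquad X_j:=\varphi_{r_j}*X_{j-1}\quad(0\le j\le j_*).
\]
These fields are $2$-Lipschitz and bounded by $Cr_{j_*}$.

We have $\nabla X_0=\zeta\,(\varphi_{r_0}*\nabla Y)+O(r_0L^{-1/2})$. Since $\cK$ is convex, $\varphi_{r_0}*\nabla Y\in\cK$ wherever $D\le r_0$. Thus, by \eqref{sigma},
\[
\int\sigma:\nabla X_0\ge c_1|S\cap\La_L|-C\big(\sqrt\eps+e^{-cr_0}+r_0L^{-1/2}\big)L .
\]
On the other hand,
\[
X_0=\sum_{0\le j<j_*}\varphi_{r_j}*\big(X_{j-1}-\varphi_{r_{j+1}}*X_{j-1}\big)+\varphi_{r_{j_*}}*X_{j_*-1}.
\]
In each term, the field convolved with $\varphi_{r_j}$ is bounded by $Cr_j$ and supported in $\La_{4L/3}$. So \eqref{dual} gives $\int\sigma:\nabla X_0\le C\sum_{j\le j_*}J_{r_j}$.

The inequality obtained by combining the two bounds no longer contains $Y$. We integrate it with respect to $\nu$, and use \eqref{mass} and Lemma~\ref{force}. After division by $L$,
\[
c_1\eta/3\le C\big(\sqrt\eps+r_0^{-\alpha/2}+r_0L^{-1/2}\big)+Cr_0\sqrt\cD .
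\]
With our order of choice of $\eps$, $r_0$ and $L$, this yields $\cD\ge c$.
\end{proof}

We now combine all scales by means of the IMS localization formula, familiar from the theory of Schr\"odinger operators.

\begin{theorem}\label{hardy}
Let $z$ and $n$ be sufficiently large, let $L_1\ge n$ be a power of $2$, and let $\mu=\mu^+_{\La_N}$, where $\La_N\supset\La_{4L_1}(x)$. There is an event $\cN$ with $\mu(\cN)\le Ce^{-cL_1}$ such that, for all bounded $f$,
\[
\int_{\cL_n(x)\setminus\cN}f^2\,d\mu\le C_z\Big(\sum_{k=1}^{10\ell(L_1)}k^{d-A}K(k)\Big)\cE_{\La_N}(f)+Cn^{-1/2}\|f\|^2 .
\]
\end{theorem}

\begin{proof}
We translate $x$ to the origin. Below, $L$ and $L'$ are powers of $2$ in $[n,2L_1]$. Let $\cN$ be the event that $u_{2L_1}>\frac12$, or that a droplet of diameter $>\eta L_1$ meets $\La_{3b}$. Lemma~\ref{peierls} bounds its probability.

On $\cL_n(0)\setminus\cN$, by (G1), there is a contour of diameter $D\in[n,\eta L_1]$ inside $\La_{3b+D}$. Then $u_L\ge1$ for the scale $L\in(D/(2\eta),D/\eta]$. Put
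\[
\vartheta_L:=\tfrac\pi2\min\{1,(2u_L-1)_+\},\qquad v_L:=\sin\vartheta_L\prod_{L'>L}\cos\vartheta_{L'} .
\]
We have $\sum_{L\le L_1}v_L^2\le1$, with equality on $\cL_n(0)\setminus\cN$. Proposition~\ref{coerc} applies to $fv_L$ for each $L\le L_1$. So the left hand side in the theorem is at most $C\sum_{L\le L_1}\cD_L(fv_L)$.

Let $\Pi$ be one of the operators $E_y$, $\Pi_{y,k}$. It occurs in $\cD_L$ exactly for $L\ge L_*$, with some $L_*$. Let $\gamma,\gamma'$ be conditionally independent under $\Pi$, and mark values at $\gamma'$ by a prime. Then $\|h-\Pi h\|^2=\frac12\mathbf E(h-h')^2$ for every $h$. Spherical coordinates define a $1$-Lipschitz map, and therefore
\[
\sum_{L_*\le L\le L_1}(fv_L-f'v'_L)^2\le2(f-f')^2+2\min(f^2,f'^2)\sum_{L\ge L_*}(\vartheta_L-\vartheta'_L)^2 .
\]

For $L\ge L_*$, the sets $S_{\ell(L)}$ of the two configurations differ only in $\La_{12\ell(L)}(y)$. Hence $|\vartheta_L-\vartheta_L'|\le C\ell(L)^d/L$. If this difference is not zero, then one of the two configurations has $u_L\le2$ and has a cell of $S_{\ell(L)}\cap\La_L$ in that cube. A given configuration has this property for at most $C\ell(L)^dL$ cells $y$. We bound $\min(f^2,f'^2)$ by the value at this configuration, and sum over $y$ and $k$. The result is
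\[
\sum_{L\le L_1}\cD_L(fv_L)\le2\cD_{L_1}(f)+C\|f\|^2\sum_L\frac{\ell(L)^{3d}}L\le2\cD_{L_1}(f)+Cn^{-1/2}\|f\|^2 .
\]

It remains to bound $\cD_{L_1}(f)$. By Lemma~\ref{rough}, $\sum_y\|f-E_yf\|^2\le C_z\cE_{\La_N}(f)$. By Lemma~\ref{cond}(i) and the product property of the Poincar\'e inequality, $\sum_y\|f-\Pi_{y,k}f\|^2\le Ck^dK(k)\cE_{\La_N}(f)$.
\end{proof}

\section{Spectral gap in a pure phase}\label{s6}

We begin with a rough bound, which will make the sum in Theorem~\ref{hardy} converge.

\begin{lem}\label{poly}
Let $d\ge3$ and let $z$ be sufficiently large. Then $K(R)\le C_zR^p$ for all $R\ge1$, where $p:=5d(d+2)$.
\end{lem}

\begin{proof}
Take $A=d+2$. Let $R$ be large, depending on $z$, and let $U\subset\La_R$. Put $n:=\lceil R^{1-1/(4d)}\rceil$, choose a power of two $L_1\in[R^{d+1},2R^{d+1})$, and let $N:=5L_1$. Then $10\ell(L_1)\le b\le R^{1-1/(5d)}$, so that the sum in Theorem~\ref{hardy} is at most $CK(b)$.

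With $g$ from Lemma~\ref{dom} and $\mu=\mu^+_{\La_N}$, put $h_t:=e^{-tH_{\La_N}}(1+g)$. We have
\[
\frac d{dt}\mu(h_t\log h_t)\le-4\cE_{\La_N}(\sqrt{h_t}),\qquad0\le\mu(h_t\log h_t)\le C_zR^d .
\]
Hence there is $t\le R^{d+1}K(b)$ with $K(b)\cE_{\La_N}(\sqrt{h_t})\le C_z/R$. For $x\in b\Z^d\cap\La_{2R}$, Theorem~\ref{hardy} gives
\[
\int_{\cL_n(x)}h_t\,d\mu\le C_zR^{-1}+Cn^{-1/2}+C\exp(C_zR^d-cR^{d+1}).
\]
There are at most $CR^{1/4}$ such $x$, so the sum over them tends to $0$ as $R\to\infty$.

By Lemma~\ref{dom}, for every $\gamma$, the measure $\mathsf QP_t(\gamma,\cdot)$ gives small probability to the union of these events. By Lemma~\ref{sweep}(ii), any two transition probabilities of $\mathsf T:=\mathsf QP_t\mathsf B$ are then within $\frac12$ in total variation. So the selfadjoint operator $\mathsf T\mathsf T^*$ halves the oscillation of bounded functions. By the spectral theorem, $\|\mathsf Tf\|^2\le\frac12\|f\|^2$ for all $f$ of mean zero. For such $f$,
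\[
\|f\|\le C\|f-\mathsf Tf\|\le C\big(\|f-\mathsf Qf\|+\|f-P_tf\|+\|f-\mathsf Bf\|\big)\le C\big((t+K(b))\,\cE_U(f)\big)^{1/2}.
\]
Thus $K(R)\le R^{d+2}K(R^{1-1/(5d)})$ for all large $R$. Iterating this bound and using Lemma~\ref{rough}, we get the assertion.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}[Poincar\'e inequality at coexistence]\label{main}
For every $d\ge3$, there is $z_0$ such that, for every $z\ge z_0$, there is $\lambda>0$ with the following properties.
\begin{enumerate}
\item[\rm1)] For every finite set $U$ of cells and all bounded $f$, we have $\cE_U(f)\ge\lambda\Var_{\mu_U^+}(f)$.
\item[\rm2)] For $\mu=\mu^+$ and for $\mu=\mu^-$, we have $\cE(F)\ge\lambda\Var_\mu(F)$ for all $F\in D(\cE)$. Thus $0$ is a simple eigenvalue of $H$, and the rest of the spectrum lies in $[\lambda,\infty)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $A=p+d+2$. By Lemma~\ref{poly}, the coefficient of $\cE_{\La_N}(f)$ in Theorem~\ref{hardy} is bounded by a constant $\theta^{-1}$ which depends only on $d$ and $z$. Let $\eps_n=Cn^{-1/2}$ be the other coefficient.

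{\it Step 1.} We transfer this estimate to an arbitrary $U$. Write $\cL=\cL_n(x)$. By Theorem~\ref{hardy} and the Feynman--Kac formula, the stationary process in $\La_N$ satisfies
\[
\mathbf E\exp\Big(\theta\int_0^t\one_{\cL\setminus\cN}\,ds\Big)\le e^{\theta\eps_nt}.
\]
Since $\mathsf Q$ preserves $\mu_U^+$, Lemma~\ref{dom} gives, for the stationary process in $U$,
\[
\mathbf E\exp\Big(\theta\int_0^t\one_\cL\,ds\Big)\le C_U\big(e^{\theta\eps_nt}+\theta te^{\theta t}\mu^+_{\La_N}(\cN)\big).
\]
Here $C_U$ does not depend on $t$, $L_1$, $N$. Letting $L_1,N\to\infty$ removes the last term. The semigroup $\exp(t(\theta\one_\cL-H_U))$ preserves positivity, so its quadratic form at every bounded $f$ is $O(e^{\theta\eps_nt})$. By the spectral theorem, $\theta\one_\cL-H_U\le\theta\eps_n$. Together with \eqref{spec}, this bounds the operator norm:
\begin{equation}\label{norm}
\|\one_{\cL_n(x)}P_t\|^2\le(\theta t)^{-1}+\eps_n .
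\end{equation}

{\it Step 2.} Let $\delta>0$ be small, depending only on $d$. Put $t_0:=2/(\theta\delta^2)$, and then take $n$ large, depending on $z$, $\delta$ and $t_0$. In particular, $\|\one_{\cL_n(x)}P_{t_0}\|\le\delta$ by \eqref{norm}, and the probability of failure in Lemma~\ref{sweep}(ii) is at most $\delta$. Consider the selfadjoint Markov kernel
\[
\mathsf T:=P_{t_0}\mathsf B\mathsf B^*P_{t_0}.
\]
Start two copies of this chain from independent samples of $\mu_U^+$. Couple the steps $\mathsf B$, $\mathsf B^*$ as in Lemma~\ref{sweep}. Couple the steps $P_{t_0}$ by common birth proposals and lifetimes. During such a step, a cell can become a disagreement only when a birth is proposed in it while an adjacent cell is a disagreement.

Suppose that the copies differ after $m$ steps of $\mathsf T$. Tracing a disagreement backwards, we find $x_1,\dots,x_m\in b\Z^d$ with the following two properties.
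\begin{enumerate}
\item[(a)] Just after the $i$-th application of $\mathsf B$, there is a disagreement in $\La_{b/2}(x_i)$.
\item[(b)] If $D_i:=\dist(x_i,x_{i+1})\ge3^{d+3}b$, there is a path of at least $D_i/2$ adjacent cells, starting within distance $Cb$ of $x_i$, in which births are proposed in succession during the intervening time $2t_0$.
\end{enumerate}

Fix the sequence $(x_i)$. The events in (b) are independent for different $i$. The mean number of such paths of $j$ cells is at most $Cb^d(Czt_0)^j/j!$. So, for large $n$, property (b) has probability at most $\prod_iq(D_i/b)$, where $q(s):=1$ for $s<3^{d+3}$ and $q(s):=e^{-2s}$ otherwise.

If (a) holds, then one of three things happens at $m/3$ or more of the indices $i$. Either the first copy is in $\cL_n(x_i)$ just before $\mathsf B$, or the second copy is, or neither is and the coupling of Lemma~\ref{sweep}(ii) fails. For a prescribed set of $j$ indices, each alternative has probability at most $\delta^j$. For the third one, this follows by successive conditioning. For the first two, note that each copy is a stationary chain. The probability is thus a matrix element, between constant functions, of a product of contractions in which $j$ factors have the form $P_{t_0}\one_{\cL_n(x_i)}$.

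Using the Cauchy--Schwarz inequality and summing over the sequences, we find that the copies differ with probability at most
\[
C_U\big(3\cdot2^m\delta^{m/3}\big)^{1/2}\Big(\sum_{x\in\Z^d}q(\dist(0,x))^{1/2}\Big)^m\le C_U'\,4^{-m},
\]
provided that $\delta$ is small enough.

{\it Step 3.} For bounded $f$ of mean zero, it follows that $\|\mathsf T^mf\|=O(2^{-m})$. Since $\mathsf T$ is selfadjoint, $\|\mathsf Tf\|\le\frac12\|f\|$. By \eqref{spec} and Lemma~\ref{sweep},
\[
\|f\|^2\le4\|f-\mathsf Tf\|^2\le C\big(t_0+K(b)\big)\cE_U(f).
\]
Neither $t_0$ nor $b$ depends on $U$, and 1) is proved.

For a bounded local $F$, the integrand in \eqref{birth} is bounded and local. So both sides of 1) converge as $U\uparrow\Z^d$. Taking the closure gives 2) for $\mu^+$, and the case of $\mu^-$ is symmetric.
\end{proof}

The laws of $\gamma^-$ under $\mu^+$ and $\mu^-$ are the vapour and the liquid phase of the one-component Widom--Rowlinson gas, also known as the area-interaction process. Applying Theorem~\ref{main} to functions of $\gamma^-$, we obtain a statement about identical particles.

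\begin{cor}
Let $d\ge3$ and $z\ge z_0$. Consider the dynamics with death rate $1$ and birth rate $z\exp(-z|B(x,1)\setminus\bigcup_{y\in\gamma}B(y,1)|)$. It satisfies the Poincar\'e inequality with gap at least $\lambda$ in both the vapour and the liquid phase.
\end{cor}

Let $\mathcal A_L$ be the event that $\partial\La_{L+1}$ contains no particles and $\partial\La_L$ contains no $+$ particles. Under $\mu^+(\cdot\mid\mathcal A_L)$, the configuration in $\La_L$ has law $\mu^-_{\La_L}$. So this measure describes a cube of the minus phase immersed in the plus phase. By the conditional Poisson property,
\begin{equation}\label{cost}
\mu^+(\mathcal A_L)\ge\exp(-CzL^{d-1}).
\end{equation}
Applying Theorem~\ref{main} to the density of this measure gives the following bound.

\begin{cor}[Lifetime of a droplet]
Let $d\ge3$ and $z\ge z_0$. At time $t$, the dynamics started from $\mu^+(\cdot\mid\mathcal A_L)$ is within $\exp(CzL^{d-1}-\lambda t)$ of $\mu^+$ in total variation. For $d=3$, the droplet therefore disappears in time $O(L^2)$.
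\end{cor}

Finally, we show that the restriction on the dimension is necessary. The idea of testing with a function of the volume of the minus phase is taken from \cite{BM}.

\begin{prop}
Let $d=2$ and let $z$ be sufficiently large. Then $\inf\cE(F)/\Var_{\mu^+}(F)=0$, where the infimum is over bounded local functions of positive variance.
\end{prop}

\begin{proof}
Let $L$ be large and $\ell:=\lceil\log^2L\rceil$. Let $\mathcal V$ be the number of $x\in\La_L$ which lie in a component of $W_{x,\ell}^c$ of sign $-$. For such an $x$, a droplet of diameter $\ge\ell/2$ meets $\La_\ell(x)$. Hence $\mu^+(\mathcal V=0)\ge\frac12$ by Lemma~\ref{peierls}(i). Similarly, $\mu^-_{\La_{2L}}(\mathcal V=|\La_L|)\ge\frac12$. By \eqref{cost}, $\mu^+(\mathcal V\ge L^2)\ge e^{-C_zL}$.

A birth in a cell $y$ changes $\mathcal V$ by at most $C\ell^2$. It does not change $\mathcal V$ if $S_{\ell/10}$ misses $\La_{5\ell}(y)$ before the birth. Indeed, $S_{\ell/3}$ then misses this cube both before and after the birth. For $x\in\La_{\ell+1}(y)$, the components of $x$ in $W_{x,\ell}^c$ and in $W_{x,3\ell}^c$ have the same sign, as in the proof of Lemma~\ref{cond}. The latter sign is not affected by the birth.

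Put $w:=c_zL$ and $p_j:=\mu^+(\mathcal V\ge jw)$. If $c_z$ is small enough, the lower bound above yields $j\ge0$ with $(j+2)w\le L^2$ and $p_{j+2}\ge p_j/2$. Let
\[
F:=\min\{1,(\mathcal V/w-j-1)_+\}.
\]
Then $\Var_{\mu^+}(F)\ge p_j/4$. On the other hand, \eqref{birth}, Lemma~\ref{peierls}(ii), and the bound $p_j\ge e^{-C_zL}$ give
\[
\cE(F)\le C_z\,\ell^6w^{-2}\,\mu^+\big(|S_{\ell/10}\cap\La_{2L}|\,\one\{\mathcal V\ge jw\}\big)\le C_z\,\ell^6L^{-1}p_j .
\]
It remains to let $L\to\infty$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{vdB} J.~van den Berg, A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet, Comm.\ Math.\ Phys.\ 152 (1993), 161--166.

\bibitem{BCC} L.~Bertini, N.~Cancrini, F.~Cesi, The spectral gap for a Glauber-type dynamics in a continuous gas, Ann.\ Inst.\ H.~Poincar\'e Probab.\ Statist.\ 38 (2002), 91--108.

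\bibitem{Bi} A.~Bianchi, Glauber dynamics on nonamenable graphs: boundary conditions and mixing time, Electron.\ J.\ Probab.\ 13 (2008).

\bibitem{BM} T.~Bodineau, F.~Martinelli, Some new results on the kinetic Ising model in a pure phase, J.\ Stat.\ Phys.\ 109 (2002), 207--235.

\bibitem{BCDP} A.-S.~Boudou, P.~Caputo, P.~Dai Pra, G.~Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, J.\ Funct.\ Anal.\ 232 (2006), 222--258.

\bibitem{Br} Y.~Brenier, Polar factorization and monotone rearrangement of vector-valued functions, Comm.\ Pure Appl.\ Math.\ 44 (1991), 375--417.

\bibitem{CMST} P.~Caputo, F.~Martinelli, F.~Simenhaus, F.~L.~Toninelli, ``Zero'' temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion, Comm.\ Pure Appl.\ Math.\ 64 (2011), 778--831.

\bibitem{CCK} J.~T.~Chayes, L.~Chayes, R.~Koteck\'y, The analysis of the Widom--Rowlinson model by stochastic geometric methods, Comm.\ Math.\ Phys.\ 172 (1995), 551--569.

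\bibitem{DGPR} G.~De Philippis, L.~Gennaioli, A.~Pigati, F.~Rindler, Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality, arXiv:2609.34573.

\bibitem{DP} G.~De Philippis, A.~Pigati, Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, arXiv:2601.10647.

\bibitem{FT} B.~Firester, R.~Tsiamis, The anisotropic Michael--Simon inequality, arXiv:2608.31164.

\bibitem{GG} S.~Ganguly, R.~Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.

\bibitem{GH} H.-O.~Georgii, O.~H\"aggstr\"om, Phase transition in continuum Potts models, Comm.\ Math.\ Phys.\ 181 (1996), 507--528.

\bibitem{Go} A.~G\"obel, M.~Jenssen, M.~Michelen, M.~Pappik, W.~Perkins, L.~Schiller, Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps, arXiv:2606.28009.

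\bibitem{HF} D.~A.~Huse, D.~S.~Fisher, Dynamics of droplet fluctuations in pure and random Ising systems, Phys.\ Rev.\ B 35 (1987), 6841--6846.

\bibitem{IK} J.~H.~Irving, J.~G.~Kirkwood, The statistical mechanical theory of transport processes.~IV, J.\ Chem.\ Phys.\ 18 (1950), 817--829.

\bibitem{KKO} Yu.~Kondratiev, T.~Kuna, N.~Ohlerich, Spectral gap for Glauber type dynamics for a special class of potentials, Electron.\ J.\ Probab.\ 18 (2013).

\bibitem{KL} Yu.~Kondratiev, E.~Lytvynov, Glauber dynamics of continuous particle systems, Ann.\ Inst.\ H.~Poincar\'e Probab.\ Statist.\ 41 (2005), 685--702; arXiv:math/0306252.

\bibitem{MSW} F.~Martinelli, A.~Sinclair, D.~Weitz, Glauber dynamics on trees: boundary conditions and mixing time, Comm.\ Math.\ Phys.\ 250 (2004), 301--334.

\bibitem{Mc} R.~J.~McCann, A convexity principle for interacting gases, Adv.\ Math.\ 128 (1997), 153--179.

\bibitem{MS} J.~H.~Michael, L.~M.~Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, Comm.\ Pure Appl.\ Math.\ 26 (1973), 361--379.

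\bibitem{Mo} L.~Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, Comm.\ Pure Appl.\ Math.\ 38 (1985), 679--684.

\bibitem{Ru} D.~Ruelle, Existence of a phase transition in a continuous classical system, Phys.\ Rev.\ Lett.\ 27 (1971), 1040--1041.

\bibitem{Su} N.~Sugimine, A lower bound on the spectral gap of the 3-dimensional stochastic Ising models, J.\ Math.\ Kyoto Univ.\ 42 (2002), 751--788.

\bibitem{WR} B.~Widom, J.~S.~Rowlinson, New model for the study of liquid-vapor phase transitions, J.\ Chem.\ Phys.\ 52 (1970), 1670--1684.

\bibitem{Wu} L.~Wu, Estimate of spectral gap for continuous gas, Ann.\ Inst.\ H.~Poincar\'e Probab.\ Statist.\ 40 (2004), 387--409.

\end{thebibliography}

\end{document}
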